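\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rb}{\mathbb R}\newcommand{\Tb}{\mathbb T}\newcommand{\Sb}{\mathbb S}
\newcommand{\Zb}{\mathbb Z}\newcommand{\Eb}{\mathbb E}\newcommand{\Pb}{\mathbb P}
\newcommand{\Ac}{\mathcal A}\newcommand{\Bc}{\mathcal B}\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}\newcommand{\Ec}{\mathcal E}\newcommand{\Hc}{\mathcal H}
\newcommand{\Ic}{\mathcal I}\newcommand{\Kc}{\mathcal K}\newcommand{\Pc}{\mathcal P}
\newcommand{\Rc}{\mathcal R}\newcommand{\Sc}{\mathcal S}
\newcommand{\Mf}{\mathfrak M}\newcommand{\Lf}{\mathfrak L}
\newcommand{\vz}{\boldsymbol z}\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}\newcommand{\tfin}{t_{\mathrm{fin}}}
\newcommand{\Tfin}{T_{\mathrm{fin}}}\newcommand{\tf}{\widetilde f}
\newcommand{\ws}{\mathsf w}
\theoremstyle{definition}
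\newtheorem{mainthm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hilbert's sixth problem on logarithmic time scales]{Hilbert's sixth problem: derivation of the Boltzmann equation on logarithmic time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Boltzmann equation from the dynamics of hard spheres of diameter $\eps$ on the torus $\Tb^d$, for every $d\ge2$, up to times $|\log\eps|^a$ with any $a<1/3$, as long as the Boltzmann solution is regular. Earlier derivations stop at $(\log|\log\eps|)^{1/2}$ or $\log|\log\eps|$. As a consequence, the compressible Euler and incompressible Navier--Stokes--Fourier equations are obtained from Newton's laws with Knudsen numbers as small as a negative power of $|\log\eps|$. The proof is based on an explicit approximate solution of the BBGKY hierarchy, and does not use the earlier long time theorems.
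\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hilbert's sixth problem}
The sixth problem on Hilbert's list of 1900 asks for a mathematical account of the passage from atoms to continua. For a dilute gas this passage has two steps. In the \emph{kinetic limit}, a system of $N$ spheres of diameter $\eps\to0$, with $N\eps^{d-1}\approx\alpha$, is replaced by the Boltzmann equation with collision rate $\alpha$. In the \emph{hydrodynamic limit} $\alpha\to\infty$, the Boltzmann equation is replaced by a fluid equation. The two limits can be taken together only if the first is controlled over many mean free times. It is therefore important to know how large $\alpha t$, the number of collisions per particle, may be in terms of $\eps$.

The scaling is due to Grad \cite{Gra58}. Lanford \cite{Lan75} proved the kinetic limit for small $\alpha t$, and quantitative versions were given in \cite{GST14,PS17}. For a long period, larger times were accessible only near vacuum \cite{IP89} or in linear regimes at equilibrium \cite{BGS16,BGSS23}. Deng, Hani and Ma removed this restriction, first on $\Rb^d$ \cite{DHM24} and then on $\Tb^2$ and $\Tb^3$ \cite{DHM25}, where they also deduced the fluid equations. If $A$ bounds the Boltzmann solution on $[0,\tfin]$, the main theorem of \cite{DHM25} requires
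\begin{equation}\label{eq.old}
\max(1,\alpha)\cdot\max(1,A)\cdot\max(1,\tfin)\ll(\log|\log\eps|)^{1/2}.
\end{equation}
Hua \cite{Hua26} recently treated $\Tb^d$ with $d\ge4$, and reached times of order $\log|\log\eps|$. Deng, Jiang and Wu \cite{DJW26} treated short-range repulsive potentials, again with times of order $\log|\log\eps|$. Stable potentials and hard sphere fluctuations are treated on fixed time intervals in \cite{OAI26a,OAI26b}. To our knowledge, no derivation of the nonlinear equation away from vacuum goes beyond the iterated logarithm. Whether this scale can be improved is asked in the remark after Theorem 1 of \cite{DHM24}.

We replace the iterated logarithm by a power of $|\log\eps|$. The results are as follows.
\begin{itemize}
\item \textbf{Theorem \ref{th.1}: the Boltzmann equation.} The conclusion of \cite[Theorem 1]{DHM25} holds in every dimension $d\ge2$, with the right side of \eqref{eq.old} replaced by $|\log\eps|^a$ for any $a<1/3$.
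\item \textbf{Theorem \ref{th.2}: the Navier--Stokes--Fourier system.} The Knudsen number may be as small as $|\log\eps|^{-b}$ for any $b<1/6$.
\item \textbf{Theorem \ref{th.3}: the compressible Euler equations.} The Knudsen number may be as small as $|\log\eps|^{-b}$ for any $b<1/3$.
\end{itemize}

\subsection{From Newton to Boltzmann}
The setting is that of \cite{DHM25}. We fix $d\ge2$ and $\Tb^d=\Rb^d/\Zb^d$, and write $|x-y|$ for the distance on $\Tb^d$.

\subsubsection{The hard sphere dynamics}
\begin{definition}
Write $z_i=(x_i,v_i)\in\Tb^d\times\Rb^d$ and $\vz_N=(z_1,\dots,z_N)$. Let $\Dc_N$ be the set where $|x_i-x_j|\ge\eps$ for all $i\neq j$. In the \textbf{hard sphere dynamics} on $\Dc_N$, the particles move freely between collisions. When $x_j-x_i=\eps\omega$ with $\omega\in\Sb^{d-1}$, the velocities $(v,v_*)=(v_i,v_j)$ are replaced by
\begin{equation}\label{eq.scat}
v'=v+(u\cdot\omega)\omega,\qquad v_*'=v_*-(u\cdot\omega)\omega,\qquad u:=v_*-v.
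\end{equation}
\end{definition}
By Alexander's theorem \cite{Ale75} (see also \cite[Chapter 4]{CIP94}), almost every trajectory has only binary, non-grazing collisions, and finitely many of them in bounded time. The flow preserves Lebesgue measure.

\subsubsection{The grand canonical ensemble}
\begin{definition}\label{def.gc}
Let $n_0\ge0$ with $\int n_0=1$, let $\alpha>0$, and put $\mu=\alpha\eps^{1-d}$. The initial configuration $\vz(0)$ has density
\[
\frac{1}{\mathcal Z}\frac{\mu^N}{N!}\prod_{i=1}^Nn_0(z_i)\,\one_{\Dc_N}(\vz_N)
\]
on the disjoint union of the $\Dc_N$, where $\mathcal Z$ is the normalizing constant. Let $\vz(t)$ be its evolution. The \textbf{correlation functions} $f_s(t)$ are defined by
\begin{equation}\label{eq.corr}
\Eb\sum_{i_1,\dots,i_s\ \mathrm{distinct}}\phi\big(z_{i_1}(t),\dots,z_{i_s}(t)\big)=\mu^s\int\phi\, f_s(t)\dd\vz_s
\end{equation}
for bounded $\phi$. They are symmetric and supported in $\Dc_s$.
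\end{definition}

\subsubsection{The Boltzmann equation}
With the notation \eqref{eq.scat}, and for $\sigma\in\{0,\eps\}$, define
\begin{gather*}
Q^+_\sigma(g,h)(x,v)=\iint(u\cdot\omega)_+\,g(x,v')h(x+\sigma\omega,v_*')\dd\omega\dd v_*,\\
L_\sigma h(x,v)=\iint(u\cdot\omega)_-\,h(x+\sigma\omega,v_*)\dd\omega\dd v_*,\qquad Q^-_\sigma(g,h)=g\,L_\sigma h,
\end{gather*}
and $Q_\sigma=Q_\sigma^+-Q_\sigma^-$. The \textbf{Boltzmann equation}, understood in the mild sense, is
\begin{equation}\label{eq.bol}
(\partial_t+v\cdot\nabla_x)n=\alpha Q_0(n,n),\qquad n(0)=n_0.
\end{equation}

\subsubsection{Main result 1}
\begin{mainthm}\label{th.1}
Fix $d\ge2$, $\beta>0$ and $0<a<1/3$. There exist $\theta=\theta(d,a)>0$ and $\eps_0=\eps_0(d,\beta,a)>0$ with the following property. Let $\eps\le\eps_0$, and let $\alpha,A,\tfin>0$ satisfy
\begin{equation}\label{eq.new}
\max(1,\alpha)\cdot\max(1,A)\cdot\max(1,\tfin)\le|\log\eps|^{a}.
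\end{equation}
Let $n\ge0$ solve \eqref{eq.bol} on $[0,\tfin]$, with $\int n_0=1$ and
\begin{equation}\label{eq.hyp}
\sup_{0\le t\le \tfin}\big\|e^{2\beta|v|^2}n(t)\big\|_{L^\infty}\le A,\qquad \big\|e^{2\beta|v|^2}\nabla_xn_0\big\|_{L^\infty}\le A.
\end{equation}
Then the correlation functions of Definition \ref{def.gc} satisfy
\begin{equation}\label{eq.concl}
\big\|f_s(t)-n(t)^{\otimes s}\one_{\Dc_s}\big\|_{L^1}\le\eps^\theta
\end{equation}
for all $t\in[0,\tfin]$ and all $1\le s\le|\log\eps|$.
\end{mainthm}

\begin{remark}
(1) The hypothesis \eqref{eq.hyp}, the norm in \eqref{eq.concl} and the range of $s$ are those of \cite{DHM25,Hua26}. For small $\eps$, every triple $(\alpha,A,\tfin)$ allowed there is allowed here. We have not tried to optimize $\theta$.

(2) The scale proposed as a possible goal in \cite{DHM24} is $|\log\eps|$. We do not reach it, and we do not claim that the exponent $1/3$ is sharp.
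\end{remark}

\subsection{From Newton to Euler and Navier--Stokes}
Let $\delta=\alpha^{-1}\le1$ be the Knudsen number. Call a family $(n^\delta)$ of solutions of \eqref{eq.bol} \emph{uniform} if they are nonnegative, have unit mass, and satisfy \eqref{eq.hyp} with $A,\beta$ independent of $\delta$. For bounded $\varphi$, let $\pi_t[\varphi]=\mu^{-1}\sum_i\varphi(z_i(t))$.

\subsubsection{Main result 2: the Navier--Stokes--Fourier limit}
Let $(\mathbf u,\rho)$ be a smooth mean zero solution on $[0,\Tfin]$ of
\[
\partial_t\mathbf u+\mathbf u\cdot\nabla \mathbf u-\mu_1\Delta \mathbf u=-\nabla p,\qquad \operatorname{div}\mathbf u=0,\qquad \partial_t\rho+\mathbf u\cdot\nabla\rho=\mu_2\Delta\rho,
\]
where $\mu_1,\mu_2$ are the hard sphere transport coefficients. Put
\[
\Mf^\delta(t,x,v)=\frac{e^{-|v|^2/2}}{(2\pi)^{d/2}}\Big[1+\delta\Big(\frac{d+2-|v|^2}{2}\rho(\delta t,x)+v\cdot\mathbf u(\delta t,x)\Big)\Big].
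\]
For $d\in\{2,3\}$ and small $\delta$, there is a uniform family on $[0,\Tfin/\delta]$ with $\sup_t\|n^\delta(t)-\Mf^\delta(t)\|_{L^1}\lesssim\delta^{3/2}$. This is the result of \cite{BU91,GT20}, in the form recorded in \cite[Section 1.3]{DHM25}.

\begin{mainthm}\label{th.2}
Take any such family, and start the particle system from $n_0=n^\delta(0)$ with $\alpha=\delta^{-1}$. Fix $0<b<1/6$. If $\eps$ is small and $\delta\ge|\log\eps|^{-b}$, then uniformly for $t\le\Tfin/\delta$ and $|\varphi|\le1$,
\[
\|f_1(t)-\Mf^\delta(t)\|_{L^1}+\Big\|\pi_t[\varphi]-\int\varphi\,\Mf^\delta(t)\Big\|_{L^2(\Pb)}\lesssim\delta^{3/2}.
\]
\end{mainthm}
\begin{proof}
The left side of \eqref{eq.new} is $O(\delta^{-2})$, so Theorem \ref{th.1} applies with any $a\in(2b,1/3)$. By \eqref{eq.corr},
\[
\Eb\,\pi_t[\varphi]=\int\varphi f_1,\qquad \Eb\,\pi_t[\varphi]^2=\int\varphi^{\otimes2}f_2+\mu^{-1}\int\varphi^2f_1.
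\]
Hence $\Eb|\pi_t[\varphi]-\int\varphi\, n^\delta(t)|^2\lesssim\eps^\theta$. Since $\eps^{\theta/2}\le\delta^{3/2}$, the claim follows.
\end{proof}

\subsubsection{Main result 3: the compressible Euler limit}
Let $(\rho,\mathbf u,\mathsf T)$ be a smooth solution on $[0,\Tfin]$ of the compressible Euler equations for a monatomic ideal gas, with $\rho,\mathsf T>0$ and $\int\rho=1$. Put $\Mf=\rho\,(2\pi\mathsf T)^{-d/2}e^{-|v-\mathbf u|^2/(2\mathsf T)}$. For $d\in\{2,3\}$ and small $\delta$, the Hilbert expansion gives a uniform family on $[0,\Tfin]$ with $\sup_t\|n^\delta(t)-\Mf(t)\|_{L^1}\lesssim\delta$; see \cite{Caf80,GJJ10} and \cite[Section 1.3]{DHM25}.

\begin{mainthm}\label{th.3}
Take any such family, and start the particle system from $n_0=n^\delta(0)$ with $\alpha=\delta^{-1}$. Fix $0<b<1/3$. If $\eps$ is small and $\delta\ge|\log\eps|^{-b}$, then uniformly for $t\le\Tfin$ and $|\varphi|\le1$,
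\[
\|f_1(t)-\Mf(t)\|_{L^1}+\Big\|\pi_t[\varphi]-\int\varphi\,\Mf(t)\Big\|_{L^2(\Pb)}\lesssim\delta.
\]
\end{mainthm}
\begin{proof}
The left side of \eqref{eq.new} is now $O(\delta^{-1})$, and the previous proof applies with $a\in(b,1/3)$.
\end{proof}

\subsection{Ideas of the proof}
In \cite{DHM24,DHM25}, time is divided into $\Lf$ layers, and the collision histories are truncated in each layer. The truncation thresholds grow doubly exponentially in $\Lf$, and the constants in the cutting algorithm grow like $C^{\Lf^2}$. This is the origin of \eqref{eq.old}. We avoid both losses by separating the construction of an approximate solution from its comparison with the particle system.

\subsubsection{An approximate solution}
We regard the BBGKY hierarchy as a perturbation of a simpler system. In that system, particles are removed and injected at the loss and gain rates of the kinetic equation. We expand in the difference, over the whole time interval at once, and truncate at a very high order. The terms are indexed by trees. Each vertex has one marked outgoing edge, whose contribution cancels exactly unless the edge branches again or touches another trajectory. This is a local form of the centering behind the correlation errors of \cite{PS17} and the cumulants of \cite{DHM24}.

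\subsubsection{Few edges can branch at any given time}
We do not try to gain a power of $\eps$ from every recollision. We gain one only from each \emph{terminal node}, which is a last vertex on its branch that occurs far from all other particles. For this we hide the edges issued from the node until their first contact. An exposure argument of this kind, with the same distinction between gain and loss vertices, appears in \cite{OAI26a}. Separately, we show that few particles have a close neighbor at any given time. That estimate uses spanning trees of contacts, as in \cite{BGSS23}. It also uses a polynomial bound on the total momentum exchanged in collisions, of the type proved by Serre \cite{Ser21} on $\Rb^d$. No bound on the number of collisions is needed.

Together these estimates show that, in a tree with $N$ leaves, only about $|\log\eps|^{-2/3}N$ edges are able to branch at a typical time. The time integrals then give a factor $|\log\eps|^{-1/3}$ at \emph{every} vertex, and the expansion converges geometrically.

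\subsubsection{Stability}
The true correlation functions come from a probability measure, so large collision histories in a short layer can be excluded by Markov's inequality. We show that if the approximation is accurate for $p|\log\eps|^{O(1)}$ particles at the start of a layer, then it is accurate for $p$ particles at the end. The use of layers with decreasing thresholds follows \cite{DHM24}, but here the thresholds grow only exponentially in $\Lf$.

\subsection{Plan for the rest of this paper}
Section \ref{sec.2} constructs the approximate solution and states the main estimate, Proposition \ref{prop.main}. Section \ref{sec.3} contains the two geometric estimates. Proposition \ref{prop.main} is proved in Section \ref{sec.4}, and Theorem \ref{th.1} in Section \ref{sec.5}.

\section{The approximate solution and its diagrams}\label{sec.2}

\subsection{Parameters and the reference solution}
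We may assume $A\ge1$. Write $\ell=|\log\eps|$, $\langle v\rangle=(1+|v|^2)^{1/2}$, and
\begin{gather*}
T=\max(1,\tfin),\qquad \Theta=\max(1,\alpha)AT\le\ell^a,\qquad \alpha_0=\min(1,\alpha),\\
\kappa=\tfrac13\big(\tfrac13-a\big),\qquad \beta_0=\kappa\beta/8,\qquad B=A\ell^\kappa,\qquad \tau=T\ell^{\kappa-1/3}.
\end{gather*}
These choices give
\begin{equation}\label{eq.par}
\alpha\tau B\le\alpha_0\ell^{-\kappa},\qquad \alpha TB\ell^{-1/3}\le\ell^{-2\kappa}.
\end{equation}
Constants $C$ depend on $(d,\beta,a)$, and $\eps$ is always small in terms of $(d,\beta,a)$. In the expressions $K^C$ and $K^{CN}$ below, where $K\ge\ell$, the constant $C$ depends only on $d$. All times lie in $[0,\tfin]$.

It is convenient to center at a solution of the Enskog equation. The weighted norm in the next proof is classical; compare \cite[Appendix A]{DHM24}. The bound on the gain term uses Carleman's coordinates \cite{Car57}.

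\begin{proposition}\label{prop.ens}
There is a mild solution $f\ge0$ of $(\partial_t+v\cdot\nabla_x)f=\alpha Q_\eps(f,f)$ on $[0,\tfin]$ with $f(0)=n_0$ and
\begin{equation}\label{eq.fn}
|f-n|\le\eps^{1/2}e^{-\beta|v|^2}.
\end{equation}
The functions $\nu=\alpha L_\eps f$ and $q=\alpha Q_\eps^+(f,f)$ satisfy
\begin{equation}\label{eq.q}
0\le\nu\le C\alpha A\langle v\rangle,\qquad 0\le q\le CA\Theta^\kappa\,(\nu+T^{-1})\,e^{-4\beta_0|v|^2}.
\end{equation}
\end{proposition}
\begin{proof}
For $\beta_1\in\{2\beta,3\beta/2\}$, let $\beta(t)=\beta_1-\beta t/(2T)$ and
\[
\|g\|_*=\sup e^{-C_1\Theta^2t/T}e^{\beta(t)|v|^2}|g|.
\]
Conservation of energy gives $|Q^\pm_\sigma(g,h)|\le C\langle v\rangle e^{-\beta(t)|v|^2}$ when $|g|,|h|\le e^{-\beta(t)|v|^2}$. Suppose that one of $g,h$ is bounded by $2Ae^{-\beta(t)|v|^2}$. Then the integral of $\alpha Q_\sigma^\pm(g,h)$ along characteristics has norm at most
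\[
\sup_v\frac{C\Theta\langle v\rangle}{C_1\Theta^2+\beta|v|^2/2}\le\frac1{20}
\]
times the norm of the other function, provided that $C_1$ is large.

Apply this with $\beta_1=2\beta$ to the equation for $n(t,x+y,v)-n(t,x,v)$. By \eqref{eq.hyp},
\[
|n(t,x+y,v)-n(t,x,v)|\le 2A|y|e^{C_1\Theta^2}e^{-3\beta|v|^2/2}.
\]
Now take $\beta_1=3\beta/2$. The equation for $g=f-n$ has the source $\alpha(Q_\eps-Q_0)(n,n)$, whose integral has norm at most $A\eps e^{C_1\Theta^2}$. Since $\Theta^2\le\ell^{2/3}$, we have $Ae^{C_1\Theta^2}\le\eps^{-1/8}$. So the equation defines a contraction of the ball $\|g\|_*\le\eps^{3/4}$, and its fixed point satisfies \eqref{eq.fn}. The negative part $f_-$ vanishes initially and satisfies
\[
(\partial_t+v\cdot\nabla_x)f_-\le\alpha\big[Q_\eps^+(f_-,|f|)+Q_\eps^+(|f|,f_-)+Q_\eps^-(f_-,|f|)\big].
\]
Therefore $\|f_-\|_*\le\frac12\|f_-\|_*$, and $f\ge0$. The bound on $\nu$ follows.

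In $Q_0^+(f,f)$ write $u=\rho\omega+\rho'\omega'$, with $\rho,\rho'>0$ and $\omega'$ a unit vector orthogonal to $\omega$. This gives
\[
Q_0^+(f,f)=\int\rho\,(\rho')^{d-2}f(v+\rho\omega)f(v+\rho'\omega')\dd\rho\dd\rho'\dd\omega'\dd\omega,
\]
where the measure on orthonormal pairs $(\omega,\omega')$ is symmetric. Bound the factor with the smaller radius by $2A$, and integrate in that radius. We obtain $Q_0^+(f,f)\le CA\int|u|f(v+u)\dd u\le CA\,L_0f$. We also have $|f(t,x+\eps\omega,v)-f(t,x,v)|\le3\eps^{1/2}e^{-\beta|v|^2}$ and $\alpha\eps^{1/2}\le T^{-1}$. Hence
\[
q\le CA(\nu+T^{-1})\langle v\rangle.
\]
On the other hand, $q\le C\alpha A^2\langle v\rangle e^{-\beta|v|^2}\le CA\Theta(\nu+T^{-1})\langle v\rangle e^{-\beta|v|^2}$. The geometric mean of these bounds, with weights $1-\kappa$ and $\kappa$, proves \eqref{eq.q}.
\end{proof}

We fix Borel representatives for which the pointwise bounds above hold everywhere. For almost every $(t,z)$, with $z(s)=(x-(t-s)v,v)$,
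\begin{equation}\label{eq.phantom}
f(t,z)=e^{-\int_0^t\nu(\sigma,z(\sigma))\mathrm d\sigma}n_0(z(0))+\int_0^te^{-\int_s^t\nu(\sigma,z(\sigma))\mathrm d\sigma}q(s,z(s))\dd s.
\end{equation}

\subsection{The approximate solution}
We consider sequences $h=(h_k)_{k\ge0}$ of symmetric Borel functions, defined pointwise. The function $h_k$ vanishes outside $\Dc_k$, and at points whose backward trajectory is undefined. A contact configuration is always written with incoming velocities. On $\Dc_k$ define
\begin{gather*}
(\Cc h)_k(\vz_k)=\alpha\sum_{i=1}^k\iint\big((v_*-v_i)\cdot\omega\big)\,h_{k+1}(\vz_k^{i,\omega,v_*})\dd\omega\dd v_*,\\
(\Kc h)_k=\sum_{i=1}^k\nu(t,z_i)\,h_k,\qquad (\Ic h)_k=\sum_{i=1}^kq(t,z_i)\,h_{k-1}(\vz_k\setminus z_i),\qquad \Bc=\Cc+\Kc-\Ic.
\end{gather*}
Here $\vz_k^{i,\omega,v_*}$ is obtained by adding a particle at $(x_i+\eps\omega,v_*)$, and applying \eqref{eq.scat} to the pair if $(v_*-v_i)\cdot\omega>0$. Thus $\Cc$ is the BBGKY collision operator. Let $\Sc(t)$ denote transport by the hard sphere flow. Let $\Sc_\nu(t,s)$ denote the same transport from time $s$ to time $t$, multiplied by $\exp(-\sum_i\int_s^t\nu)$ along the trajectory.

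Let $\eta\subset\Tb^d$ be the set of positions in an independent copy of $\vz(0)$. Directly from Definition \ref{def.gc},
\begin{equation}\label{eq.init}
f_k(0,\vz_k)=n_0^{\otimes k}\one_{\Dc_k}\cdot\Eb_\eta\prod_{i=1}^k\one\{\operatorname{dist}(x_i,\eta)\ge\eps\}.
\end{equation}
Let $\mathbf f(0)$ be this sequence, with zeroth component $1$. Set $g^{(-1)}=0$ and, for $j\ge0$,
\begin{equation}\label{eq.gj}
g^{(j)}(t)=\one_{j=0}\,\Sc_\nu(t,0)\mathbf f(0)+\int_0^t\Sc_\nu(t,s)\big(\Ic g^{(j)}+\Bc g^{(j-1)}\big)(s)\dd s.
\end{equation}
Since $(\Ic h)_k$ involves only $h_{k-1}$, this defines $g_k^{(j)}$ by induction on $j$ and $k$. By the same induction, $|g_k^{(j)}|$ is bounded by a polynomial in the velocities times $e^{-\beta\sum|v_i|^2}$.

For an integer $R$, to be chosen in Section \ref{sec.5}, the \textbf{approximate solution} is
\[
\tf=\sum_{j<R}g^{(j)}.
\]
It satisfies $\tf(0)=\mathbf f(0)$. Along each trajectory, the derivative of $g^{(j)}$ is $(\Ic-\Kc)g^{(j)}+\Bc g^{(j-1)}$. Summing in $j$, we get for $t\le s$
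\begin{equation}\label{eq.approx}
\tf(s)=\Sc(s-t)\tf(t)+\int_t^s\Sc(s-\sigma)\big(\Cc\tf-\Bc g^{(R-1)}\big)(\sigma)\dd\sigma.
\end{equation}

\subsection{Diagrams and associated notions}
\begin{definition}[Diagrams]\label{def.diag}
A \textbf{diagram} with $k$ roots is an ordered family of $k$ binary trees, drawn with time increasing upward. Each tree begins at the top with a root edge. Each vertex has one upper edge and two lower edges, called \textbf{old} and \textbf{new}. An edge with no vertex at its lower end is a \textbf{leaf}. The diagram carries the following labels.
\begin{enumerate}
\item Each edge is \textbf{real} or \textbf{phantom}, and only leaves can be phantom. Each leaf is \textbf{stopped} or \textbf{surviving}.
\item Each vertex is a \textbf{gain} or a \textbf{loss}, and is \textbf{plain} or \textbf{centered}. Both lower edges of a plain vertex are real. No plain vertex lies below a centered vertex.
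\item A centered vertex has exactly one \textbf{marked} lower edge, which may be real or phantom. The vertex has one of three types:
\begin{center}
\begin{tabular}{llll}
(a)& gain,& old edge real,& new edge marked;\\
(b)& gain,& old edge marked,& new edge phantom;\\
(c)& loss,& old edge real,& new edge marked.
\end{tabular}
\end{center}
\item Either all root edges are real and unmarked, or all are marked. In the second case there is no plain vertex.
\end{enumerate}
The \textbf{sign} of a diagram is $-1$ raised to the number of loss vertices plus the number of marked phantom edges.
\end{definition}
From now on $m$ and $j$ denote the numbers of plain and centered vertices, and $N=k+m+j$ is the number of leaves. For given $(k,m,j)$ there are at most $C^N$ diagrams.

\begin{definition}[Pseudo-trajectories]
Fix a top time $t$. A \textbf{parameter} for a diagram consists of the root states $\vz_k$ at time $t$, a triple $(t_e,\omega_e,v_e)\in(0,t)\times\Sb^{d-1}\times\Rb^d$ for each vertex $e$, and an end time $s_l\in(0,t)$ for each stopped leaf $l$. Surviving leaves end at time $0$. Times must decrease down each tree. An edge is \textbf{alive} between the times of its two ends. Parameters carry the product of Lebesgue and surface measures.

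The \textbf{pseudo-trajectory} runs backward from time $t$. Real edges move together as hard spheres, and phantom edges move freely. If the upper edge arrives at a vertex $e$ in the state $(x,v)$, then the old edge starts at $x$ and the new edge starts at $x+\eps\omega_e$. Their velocities are $(v,v_e)$ at a loss vertex, and the image of $(v,v_e)$ under \eqref{eq.scat} at a gain vertex. Put $b_e=((v_e-v)\cdot\omega_e)_\pm$, with $+$ for a gain and $-$ for a loss.

A parameter is \textbf{regular} if the times $t_e,s_l$ are distinct, all $b_e$ are positive, real edges never overlap, and real edges have finitely many collisions, each binary, non-grazing and away from the times $t_e,s_l$. All integrals below are over regular parameters.
\end{definition}
Let $\Ec=\sum_{i\le k}|v_i|^2+\sum_e|v_e|^2$. By conservation of energy, $\Ec$ is the sum of the squared final speeds of the leaves. It also bounds the sum of the squared speeds of the edges alive at any time. We will use the following standard facts.

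\begin{lemma}\label{lem.jac}
Among parameters with distinct times, positive $b_e$ and no real edge created in overlap with another, the irregular ones form a null set. For fixed $(s_l)$, the map from $(\vz_k,(t_e,\omega_e,v_e)_e)$ to the final states of the leaves is locally a diffeomorphism near almost every regular parameter, with Jacobian $\prod_e\eps^{d-1}b_e$. The same holds if the pseudo-trajectory is cut off at a fixed intermediate time.
\end{lemma}
\begin{proof}
The flow and the map \eqref{eq.scat} preserve Lebesgue measure and the flux measure on contact hypersurfaces. The singular trajectories are null for both measures \cite{Ale75,CIP94}. A contact state transported for a variable time sweeps out Lebesgue measure, with density $\eps^{d-1}b_e$ in the variables consisting of the states of the other edges, the state of the upper edge, and $(t_e,\omega_e,v_e)$. This uses only transversality of the flow to the hypersurface, so it also applies to phantom edges. The claims follow by induction on the number of vertices.
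\end{proof}

\begin{definition}[The associated integrals]
Two distinct edges \textbf{meet} at time $s$ if both are alive, their distance is at most $\eps$, and $s$ is not the time of a vertex to which both are attached. A leaf \textbf{touches} if it meets another edge at some time, or if it survives and ends within distance $\eps$ of $\eta$. A regular parameter is \textbf{admissible} if every marked leaf touches. Define
\begin{equation}\label{eq.w}
\ws=B^N\alpha^{m+j}e^{-2\beta_0\Ec}\prod_eb_e\prod_{l\ \mathrm{stopped}}(\nu_l+T^{-1})\cdot e^{-D}.
\end{equation}
Here $\nu_l$ is the value of $\nu$ at the end of the leaf $l$, and $D$ is the sum over all edges of the time integral of $\nu$ along the edge. Let
\[
W(k,m,j)=\sup_t\ \Eb_\eta\sum_{\mathrm{diagrams}}\int_{\mathrm{admissible}}\ws,
\]
where the roots are unmarked and the plain vertices have times in $[t-\tau,t]$. Define $W^\circ(k,j)$ in the same way with marked roots.
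\end{definition}

\subsection{The cancellation}
Fix $t\le t'\le t+\tau$. For a time dependent sequence $h$, let
\[
\Pc_{k,m}[h]=\Big(\int_{t<t_m<\dots<t_1<t'}\Sc(t'-t_1)\,\Cc\,\Sc(t_1-t_2)\,\Cc\cdots\Sc(t_{m-1}-t_m)\,\Cc\,h(t_m)\dd t_1\cdots\mathrm dt_m\Big)_k,
\]
and $\Pc_{k,0}[h]=h_k(t')$. Define $|\Pc|_{k,m}$ by replacing the kernel of $\Cc$ with its absolute value. Also set
\begin{equation}\label{eq.E}
E_k^{(j)}(t,\vz_k)=\sum_{J\subset\{1,\dots,k\}}(-1)^{k-|J|}g^{(j)}_{|J|}(t,\vz_J)\prod_{i\notin J}f(t,z_i).
\end{equation}

\begin{proposition}\label{prop.cancel}
Let $h(s)$ be one of
\[
\mathrm{(i)}\ \ \Sc(s-t)g^{(j)}(t),\qquad \mathrm{(ii)}\ \ g^{(j)}(s),\qquad \mathrm{(iii)}\ \ \int_t^s\Sc(s-\sigma)\Bc g^{(j-1)}(\sigma)\dd\sigma.
\]
Then $\big\||\Pc|_{k,m}[|h|]\big\|_{L^1}\le W(k,m,j)$. Moreover $\|E_k^{(j)}(t)\|_{L^1}\le W^\circ(k,j)$.
\end{proposition}
\begin{proof}
\emph{Step 1: expansion.} Iterate \eqref{eq.gj}, and insert \eqref{eq.init}. Each occurrence of $\Ic$ outside $\Bc$ stops a real leaf, with weight $q$. In each occurrence of $\Bc$, write out $\nu$ and $q$ as collision integrals of $f$. Represent each factor $f$ by a phantom leaf, using \eqref{eq.phantom}. Then $\Bc=\Cc+\Kc-\Ic$ becomes a sum of four kinds of vertices. Listing the old edge first, they are
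\[
+\mathrm{gain}(\text{real, real})-\mathrm{gain}(\text{phantom, phantom})-\mathrm{loss}(\text{real, real})+\mathrm{loss}(\text{real, phantom}).
\]
Add and subtract $\mathrm{gain}(\text{real, phantom})$. The six terms are exactly the types (a), (b), (c), with the marked edge real or phantom, and they have the signs of Definition \ref{def.diag}. Thus $g_k^{(j)}$ is the expectation in $\eta$ of a signed sum over diagrams with $j$ centered vertices and no plain vertex. Each term is the integral, at fixed root states, of
\begin{equation}\label{eq.exact}
\alpha^j\prod_eb_e\cdot e^{-D}\prod_{\mathrm{stopped}}q\prod_{\mathrm{surviving}}n_0\prod_{\text{real surviving}}\one\{\operatorname{dist}(x_l,\eta)\ge\eps\},
\end{equation}
where the factors are evaluated at the ends of the leaves. All integrals converge absolutely.

\emph{Step 2: involution.} Fix $\eta$, and order the leaves from left to right. If a regular parameter is not admissible, take the first marked leaf that does not touch, and switch it between real and phantom. This leaf collides with nothing, so no trajectory changes. The parameter stays regular, the set of leaves that do not touch is unchanged, and so is \eqref{eq.exact}. The sign is reversed. Hence the inadmissible parameters cancel.

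The same argument applies to (iii). There the only differences are that the first centered vertex lies in $[t,s]$, and that there is no stopping or damping above it. The switch preserves these conditions. It also applies to $E_k^{(j)}$: by \eqref{eq.phantom}, formula \eqref{eq.E} is the same sum with marked roots.

\emph{Step 3: absolute values.} Applying $|\Pc|_{k,m}$ places $m$ plain vertices above these diagrams, and admissibility persists. By \eqref{eq.hyp} and \eqref{eq.q}, the leaves contribute at most
\[
(CA\Theta^\kappa)^Ne^{-4\beta_0\Ec}\prod_{\mathrm{stopped}}(\nu_l+T^{-1}).
\]
The damping is missing only within $[t,t']$. Since $\alpha A\tau\le1$, the missing part of $D$ is at most $C\sqrt{N(N+\Ec)}\le CN+2\beta_0\Ec$. Finally $CA\Theta^\kappa\le B$, because $\Theta\le\ell^{1/3}$. So the integrand is at most $\ws$.
\end{proof}

\subsection{The main proposition}
\begin{proposition}\label{prop.main}
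Suppose $k\ge1$ and $N=k+m+j\le\exp(\ell^{1/3})$, and put $K=N\ell$. Then
\begin{equation}\label{eq.main1}
W(k,m,j)\le\ell^k\,(\alpha_0e^{-4})^m\,\ell^{-\kappa j}.
\end{equation}
For marked roots, with $m=0$,
\begin{equation}\label{eq.main2}
W^\circ(k,j)\le\min\big(\ell^k\ell^{-\kappa j},\ K^{CN}\eps^{k/(16d)}\big).
\end{equation}
\end{proposition}

\section{Treating the integral}\label{sec.3}
Throughout this section we fix a diagram with $N\le\exp(\ell^{1/3})$, and consider only parameters with $\Ec\le K^2$. Thus all speeds are at most $K$, and the set of parameters has measure at most $K^{CN}$. Note that $T,N\le K$ and $\log K\le2\ell^{1/3}$. Put
\[
r=\eps^{1-1/(2d)}.
\]

\begin{definition}
An edge is \textbf{crowded} at time $s$ if it is alive and within distance $r$ of another edge that is alive. Let $\lambda(s)$ be the number of such edges. A centered vertex $e$ is \textbf{crowded} if, at time $t_e$, its upper edge is within distance $r$ of an edge not attached to $e$. Otherwise it is \textbf{isolated}. The \textbf{nodes} are the isolated centered vertices, together with the roots if these are marked. A node is \textbf{terminal} if no other node lies below it.
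\end{definition}

\subsection{Terminal nodes}
\begin{proposition}\label{prop.term}
Suppose that $\eta$ has at most $\eps^{1/2-d}$ points. The admissible parameters with at least $p$ terminal nodes form a set of measure at most $K^{CN}\eps^{p/(16d)}$.
\end{proposition}
\begin{proof}
We may take $p$ to be an integer. At the cost of a factor $C^N$, fix a set of $p$ terminal nodes. None of them lies below another.

\emph{Step 1: short edges.} Let $s_1=\eps^{1/(4d)}$. Call a vertex in our set \emph{short} if one of its lower edges lives for a time less than $s_1$. The lower ends of these edges are not in our set. Hence, once all other times are fixed, the time of each short vertex lies in a set of length $2s_1$. The case of at least $p/2$ short vertices therefore contributes at most $K^{CN}s_1^{p/2}$, which is acceptable. In the remaining case we fix a set $U_0$ of at least $p/2$ terminal nodes, none of them short.

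\emph{Step 2: exposure times.} To each $e\in U_0$ we attach a variable $\xi_e$ and one or two \emph{fresh} edges. For a gain vertex, $\xi_e=(\omega_e,v_e)$ and both lower edges are fresh. For a loss vertex, $\xi_e=(\omega_e,v_e)$ and only the new edge is fresh. For a root, $\xi_e$ is its position and the root edge is fresh. Fix all components of the parameter, including all times, except $(\xi_e)_{e\in U_0}$.

We say that $e$ is \emph{exposed} at time $s$ if one of its fresh edges does one of the following:
\begin{enumerate}
\item[(i)] it meets another edge at time $s$;
\item[(ii)] it ends at a vertex at time $s$, within distance $r$ of an edge not attached to that vertex;
\item[(iii)] it is a surviving leaf, $s=0$, and it ends within distance $\eps$ of $\eta$.
\end{enumerate}
Since $e$ is terminal, every vertex below it is crowded. So (ii) holds whenever a fresh edge ends at a vertex. The marked edge of $e$ is fresh, and if it is a leaf then (i) or (iii) holds by admissibility. Thus $e$ is exposed at some time. Let $\sigma_e$ be the largest such time.

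If $e$ is a vertex, then
\begin{equation}\label{eq.delay}
\text{(i) requires }s\le t_e-s_0,\quad s_0:=\frac r{4K};\qquad\text{(ii) and (iii) require }s\le t_e-s_1.
\end{equation}
The second claim holds because $e$ is not short. For the first, recall that $e$ is isolated. During the time $s_0<s_1$, relative positions change by at most $r/2$. Edges created at other vertices are displaced by at most $N\eps\ll r$ in total. So during this time the two lower edges of $e$ meet no other edge. They move freely and, in backward time, away from each other.

\emph{Step 3: revealing the variables.} For $U\subset U_0$, erase the fresh edges of all $e\in U$ and everything below them. At a gain vertex in $U$, the upper edge then simply stops. At a loss vertex it continues along the old edge. Let $\Gamma_U$ be the resulting pseudo-trajectory, run backward for as long as it is defined with speeds at most $K$. It does not depend on $(\xi_e)_{e\in U}$. For $e\in U$, the \emph{rays} of $e$ are the free motions with the same initial states and lifetimes as its fresh edges. They are determined by $\Gamma_U$ and $\xi_e$.

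For $e,e'\in U$, possibly equal, let $\Ac(U,e,e')$ be the following event: a ray of $e$ satisfies (i), (ii) or (iii), subject to \eqref{eq.delay} if $e$ is a vertex, where the other edge in (i) or (ii) is an edge of $\Gamma_U$ or a ray of $e$ or $e'$. Only rays of speed at most $K$ are considered. Among the variables of $U$, this event involves only $\xi_e$ and $\xi_{e'}$.

Every parameter under consideration lies in some $\Ac(U,e,e')$, for each nonempty $U$. To see this, choose $e\in U$ with $\sigma_e$ maximal, giving preference to (ii) in case of a tie. Above the time $\sigma_e$, no fresh edge of $U$ has collided or reached a vertex. Hence, down to $\sigma_e$, the full pseudo-trajectory consists of $\Gamma_U$ and the rays of $U$, as required.

Start from $U_0$ and repeatedly remove such a pair $\{e,e'\}$. This gives at least $p/4$ events $\Ac(U_i,e_i,e_i')$, where $U_{i+1}=U_i\setminus\{e_i,e_i'\}$. There are at most $K^{CN}$ such sequences. The $i$-th event does not involve the variables of $U_{i+1}$. Integrating from the last step to the first, we see that it suffices to prove the following: with all other variables fixed,
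\begin{equation}\label{eq.onestep}
\big|\{\xi_e:\Ac(U,e,e')\text{ holds}\}\big|\le K^C\eps^{1/(4d)}.
\end{equation}

\emph{Step 4: proof of \eqref{eq.onestep}.} The edges of $\Gamma_U$, and the rays of $e'$ if $e'\ne e$, are at most $2N$ fixed $K$-Lipschitz curves.

Suppose $e$ is a root. In case (i), its position lies in the $\eps$-neighborhood of one of $2N$ curves of length at most $2KT$. In case (ii) it lies in one of $2N$ balls of radius $r$. In case (iii) it lies in one of $\eps^{1/2-d}$ balls of radius $\eps$. The total volume is at most $K^C\eps^{1/2}$.

Suppose $e$ is a vertex, with upper state $(x,v)$. Let $w$ be the velocity of the ray in question. If the other edge is the second ray of $e$, let $w$ be their relative velocity instead. In all cases $|w|\le2K$, and the event has the form
\[
|x-\vartheta w-y(\vartheta)|\le\varrho\quad\text{on }\Tb^d,
\]
where $\vartheta=t_e-s$ and $y$ is a fixed $K$-Lipschitz curve or a fixed point. For one value of $\vartheta$, this confines $w$ to a set of volume $K^C(\varrho/\vartheta)^d$, counting all periodic images.

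In case (i), $\varrho=2\eps$ and $\vartheta\in[s_0,T]$. Using a grid of mesh $\eps/K$ in $\vartheta$, we get the volume $K^C(\eps/s_0)^{d-1}\le K^C\eps^{1/4}$. In case (ii), $\vartheta\ge s_1$ is fixed and the volume is at most $K^C(r/s_1)^d\le K^C\eps^{1/4}$. In case (iii) it is at most $K^C\eps^{1/2-d}(\eps/s_1)^d=K^C\eps^{1/4}$. So $w$ lies in a fixed set $\Sigma$ with $|\Sigma|\le K^C\eps^{1/4}$.

With $u=v_e-v$, which satisfies $|u|\le2K$, the velocity $w$ is one of
\[
v+u,\qquad v+(u\cdot\omega_e)\omega_e,\qquad v+u-(u\cdot\omega_e)\omega_e,\qquad \pm\big(u-2(u\cdot\omega_e)\omega_e\big).
\]
Under the first and last maps, the image of $\mathrm d\omega_e\,\mathrm du$ has bounded density. By polar coordinates, its densities under the second and third are at most $K^C|w-v|^{1-d}$ and $K^C|w-v|^{-1}$. In each case the preimage of $\Sigma$ has measure at most $K^C|\Sigma|^{1/d}$. This proves \eqref{eq.onestep}.
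\end{proof}

\subsection{Crowded edges}
In this subsection we read pseudo-trajectories forward in time. An \emph{approach} of two edges is a time at which their distance is $\eps$ and is decreasing from the left. Its \emph{speed} is the normal component of their incoming relative velocity. A vertex $e$ is an approach of its two lower edges, with speed $b_e$.

\begin{lemma}\label{lem.impulse}
For any two edges of a regular pseudo-trajectory, the sum of the speeds of their approaches is at most $K^C$.
\end{lemma}
\begin{proof}
Let $\psi(x)$ be a function of $|x|$ on $\Tb^d$ which equals $|x|$ for $|x|\le1/8$, is constant for $|x|\ge1/4$, and is smooth away from $0$. Then $|\nabla\psi|\le C$ and $D^2\psi\ge-C$ in the sense of distributions. Consider
\[
M(s)=\sum_{\{i,i'\}}\nabla\psi(x_i-x_{i'})\cdot(v_i-v_{i'}),
\]
summed over pairs of real edges alive at time $s$. We have $|M|\le CN^2K$, and $M'\ge-CN^2K^2$ during free flight. There are at most $2N$ vertices and stopping times, and each changes $M$ by at most $CNK$.

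At a collision with $x_i-x_{i'}=\eps\omega$ and speed $I$, the velocities $v_i$ and $v_{i'}$ jump by $I\omega$ and $-I\omega$. So $M$ jumps by
\[
2I+I\sum_{i''\ne i,i'}\omega\cdot\big(\nabla\psi(x_i-x_{i''})-\nabla\psi(x_{i'}-x_{i''})\big)\ge(2-CN\eps)I\ge I.
\]
Hence the sum of $I$ over all collisions is at most $CN^2K^2T\le K^C$.

Now take any two edges, and let $\chi(s)$ be the value of $\psi$ at their relative position. The negative variation of $\chi'$ is at most $CK^2T+C\sum I\le K^C$. Just before an approach, $-\chi'$ equals its speed. At two consecutive approaches $\chi=\eps$, so $\chi'$ is nonnegative somewhere between them. The sum of the speeds is therefore at most $2K$ plus the negative variation of $\chi'$.
\end{proof}

\begin{proposition}\label{prop.crowd}
For every $s\in(0,t)$ and $p\ge0$,
\[
\int\one\{\Ec\le K^2,\ \lambda(s)\ge p\}\prod_eb_e\le K^{CN}\eps^{p/8}.
\]
\end{proposition}
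\begin{proof}
Fix the stopping times and the set of vertices above time $s$, and cut the diagram at $s$. The variables of the vertices below $s$ contribute at most $K^{CN}$. The cut diagram has $N'\le N$ leaves and $N'-k$ vertices. Let $Y$ be the set of its regular parameters with energy at most $K^2$ and $\lambda(s)\ge p$. By the Cauchy--Schwarz inequality, it suffices to show
\begin{equation}\label{eq.b2}
\int_Y\prod_eb_e^2\le K^{CN}\eps^{p/4}.
\end{equation}

\emph{Step 1: a deterministic forward evolution.} For each vertex $e$, let $c_e$ be the sum of the speeds of the approaches of its lower edges before $t_e$. By Lemma \ref{lem.impulse}, $c_e+b_e\le K^C$. For $y\in[0,K^C]^{N'-k}$, let $Y_y\subset Y$ be the set where $c_e<y_e\le c_e+b_e$ for all $e$. Then
\[
\int_Y\prod_eb_e^2=\int\mathrm dy\int_{Y_y}\prod_eb_e.
\]
Fix $y$, and let $\Psi$ map a parameter to the final states of the $N'$ leaves. On $Y_y$, the pseudo-trajectory is recovered from these states by the following rule. Start each leaf at its prescribed time. Let real edges collide and phantom edges move freely. Execute a vertex $e$ at the first approach of its lower edges at which the accumulated speed reaches $y_e$. Thus $\Psi$ is injective on $Y_y$, and Lemma \ref{lem.jac} gives
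\begin{equation}\label{eq.vol}
\int_{Y_y}\prod_eb_e=\eps^{-(d-1)(N'-k)}\,|\Psi(Y_y)|.
\end{equation}
Regard each leaf as a \emph{particle}, continued upward from an old edge to the upper edge, and removed when it arrives at a vertex along a new edge. The rule makes sense for any subset of the particles, and it commutes with translations.

\emph{Step 2: a spanning forest.} For a point of $\Psi(Y_y)$, list first the pairs of particles within distance $r$ at time $s$. Then list the pairs that come within distance $\eps$, in the order of the first time at which they do. Go through the list, and keep a pair only if it joins two different components of the graph of pairs already kept. At least $p/2$ pairs of the first kind are kept. At least $N'-k$ pairs are kept in total, because the vertices connect every particle to a root. Fix the ordered list of kept pairs and their kinds, at a cost of $K^{CN}$. Fix also the leaf velocities, which range over a set of volume $K^{CN}$.

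As position variables, use the differences of the starting positions along the kept pairs, and one position for each final component. This change of variables preserves measure. A difference of the first kind lies in a ball of volume $Cr^d=C\eps^{d-1}\eps^{1/2}$.

Consider a kept pair of the second kind. Before its contact time, neither of the two components that it joins has come within distance $\eps$ of a particle outside itself. So each has evolved on its own, according to the rule of Step 1. Up to translation, these two evolutions are determined by the earlier differences. The new difference must therefore lie within $\eps$ of a curve of length at most $2KT$ that is determined by the earlier differences. This set has volume at most $K^C\eps^{d-1}$.

Integrating from the last difference to the first gives $|\Psi(Y_y)|\le K^{CN}\eps^{(d-1)(N'-k)}\eps^{p/4}$. Together with \eqref{eq.vol}, this proves \eqref{eq.b2}.
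\end{proof}

\section{Proof of Proposition \ref{prop.main}}\label{sec.4}
We treat marked and unmarked roots together.

\subsection{The exceptional parameters}
By \eqref{eq.q} and \eqref{eq.w},
\begin{equation}\label{eq.crude}
\ws\le\alpha_0^mK^{CN}e^{-\beta_0\Ec}\prod_eb_e,\qquad b_e\le2\sqrt\Ec.
\end{equation}
Hence the region $\Ec>K^2$ contributes at most $\alpha_0^mK^{CN}e^{-\beta_0K^2/4}\le\alpha_0^m\eps^N$. By \eqref{eq.corr} and \eqref{eq.init}, $\Pb(\#\eta\ge p)\le\mu^p/p!$. So $\#\eta>\eps^{1/2-d}$ has probability at most $e^{-1/\eps}$, and this event also contributes at most $\alpha_0^m\eps^N$. From now on we assume $\Ec\le K^2$ and $\#\eta\le\eps^{1/2-d}$.

If the roots are marked, each of the $k$ trees contains a terminal node. Proposition \ref{prop.term} and \eqref{eq.crude} then give the second bound in \eqref{eq.main2}.

Let $\gamma=C_2\ell^{-2/3}$, with $C_2$ large depending on $d$. Since $\log K\le2\ell^{1/3}$, the factor $\eps^{\gamma N/(16d)}$ absorbs any of the factors $K^{CN}$ above. By Proposition \ref{prop.term}, the parameters with at least $\gamma N$ terminal nodes contribute at most $\alpha_0^mK^{-N}$. Next consider the parameters for which $\{s:\lambda(s)\ge\gamma N\}$ has length at least $\gamma T$. By Proposition \ref{prop.crowd}, integrated in $s$, and Markov's inequality, they contribute at most
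\[
\gamma^{-1}\alpha_0^mK^{CN}\eps^{\gamma N/8}\le\alpha_0^mK^{-N}.
\]
As $K\ge\ell$, the sum of all these contributions is less than half the right side of \eqref{eq.main1}.

Since $\lambda\le N$, the remaining parameters satisfy
\begin{equation}\label{eq.good}
\#\{\text{terminal nodes}\}<\gamma N,\qquad \int_0^t\lambda(s)\dd s\le2\gamma NT.
\end{equation}

\subsection{The time integrals}
Fix the diagram and the set of isolated vertices, at a total cost of $C^N$. Fix the root states and all $(\omega_e,v_e)$. It remains to integrate over the times of the \emph{events}, by which we mean the vertices and the ends of the stopped leaves.

We give each event a rate $\rho(s)$. The rate vanishes unless the edge that ends in this event is alive at time $s$. When that edge is alive with velocity $v$, we set
\[
\rho(s)=\begin{cases}
\tau^{-1}\langle v\rangle\,\one\{s\ge t-\tau\}&\text{for a plain vertex},\\
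(T\sqrt\gamma)^{-1}\langle v\rangle&\text{for an isolated centered vertex},\\
(T\sqrt\gamma)^{-1}\langle v\rangle\,\one\{\text{the edge is crowded at time }s\}&\text{for a crowded centered vertex},\\
\nu+T^{-1}&\text{for a stopped leaf}.
\end{cases}
\]
At the time of an event, the rate is evaluated on the configuration just above that event. Let $\bar\rho(s)$ be the sum of all rates. The rates at time $s$ depend only on the event times larger than $s$. Consequently
\begin{equation}\label{eq.comp}
\int\prod_{\mathrm{events}}\rho(\text{time of the event})\cdot\exp\Big(-\int_0^t\bar\rho\Big)\le1,
\end{equation}
where the outer integral is over all event times. Indeed, given the events down to a time $s'$, sum over the choice of the next event and integrate over its time. The result is at most $\int_0^{s'}\bar\rho(s)\exp(-\int_s^{s'}\bar\rho)\dd s\le1$. Applying this from the last event to the first proves \eqref{eq.comp}.

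We now bound $\int\bar\rho$ under \eqref{eq.good}. Consider the edges that are alive at time $s$ and end in an isolated vertex. None lies below another, and each has a terminal node below it. So there are at most $\gamma N$ of them. Therefore at most $\gamma N+\lambda(s)$ centered vertices have nonzero rate at time $s$. By the Cauchy--Schwarz inequality and \eqref{eq.good}, their contribution to $\int\bar\rho$ is at most
\[
\frac1{T\sqrt\gamma}\int_0^t\sqrt{(\gamma N+\lambda(s))(N+\Ec)}\dd s\le\sqrt{3N(N+\Ec)}.
\]
The plain vertices contribute at most $\sqrt{N(N+\Ec)}$, and the stopped leaves at most $D+N$. Hence
\[
\int_0^t\bar\rho\le D+CN+\beta_0\Ec.
\]
Since $b_e\le\langle v\rangle\langle v_e\rangle$, where $v$ is the velocity of the upper edge, we obtain
\[
\ws\le(CB)^N(\alpha\tau)^m(\alpha T\sqrt\gamma)^j\,e^{-\beta_0\Ec}\prod_e\langle v_e\rangle\cdot\prod_{\mathrm{events}}\rho\cdot\exp\Big(-\int_0^t\bar\rho\Big).
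\]
Apply \eqref{eq.comp}, and then integrate the Gaussian over the root states and the $(\omega_e,v_e)$. By \eqref{eq.par}, the parameters satisfying \eqref{eq.good} contribute at most
\[
(CB)^k(C\alpha\tau B)^m(C\alpha TB\ell^{-1/3})^j\le(CB)^k(C\alpha_0\ell^{-\kappa})^m(C\ell^{-2\kappa})^j.
\]
As $B\le\ell^{1/3}$ and $k\ge1$, this is less than half the right side of \eqref{eq.main1}. This proves \eqref{eq.main1} and the first bound in \eqref{eq.main2}. \qed

\section{Proof of Theorem \ref{th.1}}\label{sec.5}
Put
\[
\Lambda=\lceil\ell\rceil,\qquad\Lf=\lceil\ell^{1/3-\kappa}\rceil,\qquad R=\Lambda(2\Lambda^6)^{\Lf}.
\]
Then $\Lf\tau\ge T$ and $\log R\le C\ell^{1/3-\kappa}\log\ell$. In particular $2R\le\exp(\ell^{1/3})$. All diagrams below have $k+m\le R$ and $j\le R$, so Proposition \ref{prop.main} applies to them.

In Parts 1--3 we fix $t\le t'\le t+\tau$. For a function $h$ of $k+m$ particles given at time $t$, we abbreviate $\Pc_{k,m}[\Sc(\cdot-t)h]$ to $\Pc_{k,m}h$, and similarly for $|\Pc|_{k,m}$.

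\medskip
\textbf{Part 1: The expansion in one layer.} We use a pathwise form of Lanford's expansion; compare \cite{PS15}. Let $X$ be a finite configuration of non-overlapping spheres at time $t$. A \emph{history} of $X$ on $[t,t']$ follows the hard sphere dynamics, with additional options at each collision. We may delete one of the two particles, and let the other leave either with its outgoing velocity (sign $+$) or with its incoming velocity (sign $-$).

As in Lemma \ref{lem.jac}, almost every $X$ has finitely many histories, all with binary, non-grazing collisions at distinct times. We consider only histories of this kind. Those with $k$ survivors, listed in some order, are exactly the pseudo-trajectories with $k$ roots and only plain vertices, read forward from $t$ to $t'$. Let $\Omega_{k,N}$ be the set of $N$-particle configurations that have a history with $k$ survivors.

Fix a function $\phi$ of $k$ particles with $|\phi|\le1$. Let $F(X)$ be the sum of $\phi$ over ordered $k$-tuples of distinct particles, after $X$ has evolved by the true dynamics up to time $t'$. Let $G(X)$ be the sum, over histories of $X$ with $k$ ordered survivors, of the product of the signs times the value of $\phi$ at the survivors. Then $G$ is supported in $\bigcup_N\Omega_{k,N}$. We claim that, for almost every $X$,
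\begin{equation}\label{eq.mob}
F(X)=\sum_{X'\subset X}G(X'),\qquad|G(X)|\le2^{|X|}|X|^k.
\end{equation}

To prove this, form the signed formal sum of the states at time $s$ of all histories of all subsets of $X$. We show that it equals the sum of all subsets of the true configuration at time $s$. This holds at $s=t$, and it persists between true collisions. At a true collision $(z_1,z_2)\to(z_1',z_2')$, fix the subset of the other particles. The terms $\varnothing+\{z_1\}+\{z_2\}+\{z_1,z_2\}$ become
\[
\varnothing+\{z_1\}+\{z_2\}+\big(\{z_1',z_2'\}+\{z_1'\}-\{z_1\}+\{z_2'\}-\{z_2\}\big),
\]
which is the sum of the subsets of $\{z_1',z_2'\}$. Terms that cancel have identical futures, so they continue to cancel. Taking the $k$-particle terms at $s=t'$ gives the identity in \eqref{eq.mob}. The bound follows by M\"obius inversion, since $|F(X)|\le|X|^k$.

By Lemma \ref{lem.jac} and the area formula, every symmetric $h$ on $\Dc_N$ with Gaussian decay satisfies
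\begin{equation}\label{eq.area}
\frac{\mu^N}{N!}\int Gh=\mu^k\int\phi\,\Pc_{k,N-k}h,\qquad \frac{\mu^N}{N!}\int_{\Omega_{k,N}}|h|\le\mu^k\big\||\Pc|_{k,N-k}|h|\big\|_{L^1}.
\end{equation}
Here $N!$ counts the ways of labeling the leaves, and each vertex gives a factor $\alpha\eps^{1-d}=\mu$.

\medskip
\textbf{Part 2: Large histories contain histories of intermediate size.}
\begin{lemma}\label{lem.sub}
If $X\in\Omega_{k,N}$ and $N>M'\ge1$, then some subset of $X$ belongs to $\Omega_{k',N'}$ with $1\le k'\le k$ and $M'<N'\le2M'$.
\end{lemma}
\begin{proof}
Fix a history of $X$ with $k$ survivors. Define the \emph{past} of a particle as follows. Initially it consists of the particle itself. After a collision, each particle that remains has as its past the union of the two previous pasts.

Take $k'$ particles that are present at a given time. The union of their pasts has a history with $k'$ survivors. To construct it, keep each particle only until the last collision through which it influences one of the chosen particles, and delete it there. The chosen particles are kept, and after the given time they follow their own hard sphere dynamics. We use this only when $k'=1$, in which case the remaining motion is free, or when the given time is $t'$.

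If some past ever has more than $M'$ elements, then the first such past has at most $2M'$ elements, and we take $k'=1$. Otherwise, the pasts of the $k$ survivors have at most $M'$ elements each, and their union is $X$. Take the union of the first $k'$ of them, with $k'$ minimal such that this union has more than $M'$ elements.
\end{proof}

\textbf{Part 3: Stability over one layer.} Let $\Hc(t,p)$ be the statement
\[
\|f_k(t)-\tf_k(t)\|_{L^1}\le e^{-\ell^2p}\qquad\text{for all }1\le k\le p.
\]
\begin{proposition}\label{prop.stab}
If $2\Lambda^6p\le R$, then $\Hc(t,2\Lambda^6p)$ implies $\Hc(t',p)$.
\end{proposition}
\begin{proof}
Put $M=\Lambda^3p$ and $M'=\Lambda^6p$, and fix $k\le p$.

\emph{The approximate solution.} Let $h$ be as in Proposition \ref{prop.cancel}(iii), with $j=R$. Iterating \eqref{eq.approx} gives
\[
\tf_k(t')=\sum_{N=k}^M\Big(\Pc_{k,N-k}\tf_N(t)-\Pc_{k,N-k}[h]\Big)+\Pc_{k,M-k+1}[\tf\,].
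\]
By Propositions \ref{prop.cancel} and \ref{prop.main},
\begin{equation}\label{eq.s1}
\Big\|\tf_k(t')-\sum_{N=k}^M\Pc_{k,N-k}\tf_N(t)\Big\|_{L^1}\le2\ell^k\big(\ell^{-\kappa R}+e^{-4(M-k)}\big)\le e^{-M}.
\end{equation}

\emph{Counting histories.} Let $Y_{k',N}$ be the number of subsets of $\vz(t)$ that belong to $\Omega_{k',N}$. Suppose $k'\le k$ and $M\le N\le2M'$. We use \eqref{eq.corr}, the hypothesis, \eqref{eq.area}, and Propositions \ref{prop.cancel}(i) and \ref{prop.main}, to get
\[
\Eb Y_{k',N}=\frac{\mu^N}{N!}\int_{\Omega_{k',N}}f_N(t)\le\mu^Ne^{-2\ell^2M'}+2(\mu\ell)^{k'}(\alpha_0e^{-4})^{N-k'}.
\]
Since $\mu\le\alpha_0\ell\eps^{1-d}$ and $k'\le N/\ell^3$, it follows that
\begin{equation}\label{eq.count}
\Eb Y_{k',N}\le\alpha_0^Ne^{-3N}.
\end{equation}
Let $\Ac$ be the event that $Y_{k',N}\ge1$ for some $k'\le k$ and some $M'<N\le2M'$. By \eqref{eq.count}, $\Pb(\Ac)\le\alpha_0^ke^{-2M'}$.

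\emph{The true solution.} Define the remainder
\[
\Rc=F(\vz(t))-\sum_{X\subset\vz(t),\ |X|\le M}G(X).
\]
The torus contains at most $C\eps^{-d}$ spheres. So the bound in \eqref{eq.mob} gives $|\Rc|\le\eps^{-CM}$ almost surely. Outside $\Ac$, Lemma \ref{lem.sub} shows that no subset with more than $M'$ particles contributes to the sum in \eqref{eq.mob}. Therefore
\[
\Eb|\Rc|\le\eps^{-CM}\,\Pb(\Ac)+\sum_{M<N\le M'}2^NN^k\,\Eb Y_{k,N}\le2\alpha_0^ke^{-M}.
\]
In the last step we used $M'=\Lambda^3M$, and $2^NN^k\le e^{2N}$, which holds because $k\log N\le p\,\ell^{1/3}$. Now $\Eb F(\vz(t))=\mu^k\int\phi f_k(t')$ and $\mu\ge\alpha_0$. Hence
\begin{equation}\label{eq.s2}
\Big|\int\phi f_k(t')-\sum_{N=k}^M\frac{\mu^{N-k}}{N!}\int Gf_N(t)\Big|\le2e^{-M}.
\end{equation}

\emph{Comparison.} By \eqref{eq.mob} and the hypothesis, replacing $f_N(t)$ by $\tf_N(t)$ in \eqref{eq.s2} changes the sum by at most $\eps^{-CM}e^{-2\ell^2M'}\le e^{-M}$. By \eqref{eq.area}, the new sum is the integral of $\phi$ against the sum in \eqref{eq.s1}. Taking the supremum over $\phi$, we conclude that
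\[
\|f_k(t')-\tf_k(t')\|_{L^1}\le4e^{-M}\le e^{-\ell^2p}.\qedhere
\]
\end{proof}

\textbf{Part 4: Iteration over the layers.} Let $p_i=\Lambda(2\Lambda^6)^{\Lf-i}$, so that $p_0=R$. The statement $\Hc(0,p_0)$ holds because $\tf(0)=\mathbf f(0)$. By Proposition \ref{prop.stab} and induction, $\Hc(t,p_i)$ holds for all $t\le\min(i\tau,\tfin)$ and $i\le\Lf$. In particular,
\begin{equation}\label{eq.close}
\|f_s(t)-\tf_s(t)\|_{L^1}\le e^{-\ell^3}\qquad\text{for }s\le\ell,\ t\le\tfin.
\end{equation}

\medskip
\textbf{Part 5: Factorization of the approximate solution.} Let $E_k=\sum_{j<R}E_k^{(j)}$ for $k\ge1$. Inverting \eqref{eq.E} gives
\begin{equation}\label{eq.fact}
\tf_s=f^{\otimes s}+\sum_{\varnothing\ne H\subset\{1,\dots,s\}}E_{|H|}(\vz_H)\prod_{i\notin H}f(z_i).
\end{equation}
Let $k\le\ell$ and $c=1/(16d)$. Let $C_3=C_3(d)\ge1$ be the constant in \eqref{eq.main2}, and put
\[
c_1=\frac{c}{6C_3},\qquad j_0=\frac{c_1k\ell}{\log\ell}.
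\]
For $j\le j_0$ we have $K\le\ell^3$, and so $K^{C_3N}\le\ell^{3C_3k}\eps^{-ck/2}$. For these $j$ we use the second bound in \eqref{eq.main2}, and for $j>j_0$ we use the first. With Proposition \ref{prop.cancel}, this gives
\[
\|E_k(t)\|_{L^1}\le\ell^{2+3C_3k}\eps^{ck/2}+2\ell^k\eps^{\kappa c_1k}\le\eps^{2\theta k},\qquad\theta:=\frac{\kappa c_1}{4}.
\]
Note that $\theta$ depends only on $d$ and $a$.

The Boltzmann solution conserves mass, by \eqref{eq.hyp}. So \eqref{eq.fn} gives $\|f(t)\|_{L^1}\le1+C\eps^{1/2}$. For $s\le\ell$, \eqref{eq.fact} and \eqref{eq.fn} now imply
\[
\|\tf_s(t)-n(t)^{\otimes s}\|_{L^1}\le C\ell\eps^{2\theta}+C\ell\eps^{1/2}.
\]
Together with \eqref{eq.close}, this shows that $\|f_s(t)-n(t)^{\otimes s}\|_{L^1}\le\eps^\theta$. Since $f_s$ is supported in $\Dc_s$, restricting to $\Dc_s$ gives \eqref{eq.concl}. The proof of Theorem \ref{th.1} is complete. \qed

\end{document}
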